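# The noncommutative $L_p$-spaces of $\mathrm{SL}_3(\mathbb Z)$ have the completely contractive approximation property for $4/3\le p\le 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $L_p(\mathcal L\Gamma)$ has the completely contractive approximation property for $4/3\le p\le4$ whenever $\Gamma$ is a subgroup of $\mathrm{GL}_3$ over any field, or acts properly on a thick locally finite $\widetilde A_2$-building. For $\mathrm{SL}_3(\mathbb Z)$ this range is sharp, and the result answers a question of de la Salle. We also prove that, for lattices in $\mathrm{SL}_n$, the operator space approximation property fails as soon as $|1/p-1/2|>1/(2n-2)$. This improves the known range for every $n\ge4$. Consequently $\mathcal L\,\mathrm{PSL}_n(\mathbb Z)$ does not embed into $\mathcal L\,\mathrm{SL}_3(\mathbb Z)$ for any $n\ge4$.

## 1. Introduction

Let $\Gamma$ be a discrete group and $\mathcal L\Gamma$ its von Neumann algebra. The space $L_p(\mathcal L\Gamma)$ has the *completely contractive approximation property* (CCAP) if its identity map is a point-norm limit of finite rank complete contractions. This implies the completely bounded approximation property (CBAP), which implies the operator space approximation property (OAP). Throughout, $1<p<\infty$, and local fields are non-discrete.

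### Previous results

Junge and Ruan [JR] proved that $L_p(\mathcal L\Gamma)$ has the OAP if $\Gamma$ has the approximation property of Haagerup and Kraus.

Lafforgue and de la Salle [LS] proved that $L_p(\mathcal L\,\mathrm{SL}_3(\mathbb Z))$ fails the OAP for $p\notin[4/3,4]$. For lattices in $\mathrm{SL}_n(F)$ with $n\ge 2d-1$, the OAP fails when $|1/p-1/2|>1/(2d)$. This is proved in [LS] for non-archimedean $F$, and by de Laat and de la Salle [dLS] for $F=\mathbb R$. Lécureux, de la Salle and Witzel [LSW, Theorem 11.1] extended the failure outside $[4/3,4]$ to lattices of $\widetilde A_2$-buildings.

The remaining exponents are the subject of the following question [S2, Question 1.1]; see also [S1, Question 2.11].

> **Question (de la Salle).** Does $L_p(\mathcal L\,\mathrm{SL}_{2d-1}(\mathbb Z))$ have the OAP for some $p\neq2$? For all $p$ with $|1/p-1/2|\le 1/(2d)$?

The best positive result is due to Lai and Liu [LL]. They show that $\mathrm{SL}_3(F)$ and its lattices have the Schur multiplier approximation property $\mathrm{AP}^{\rm Schur}_{p,\rm cb}$ for $4/3\le p\le4$. That property is a necessary condition for the OAP. They leave open whether $L_p(\mathcal L\,\mathrm{SL}_3(\mathbb Z))$ has the OAP for any $p\ne2$ [LL, Question 5.5]. For nonamenable groups, Schur multiplier bounds do not in general imply Fourier multiplier bounds [GPPW].

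### New results

**Theorem A.** *Let $\Gamma$ be either*

1. *a subgroup of $\mathrm{GL}_3(\mathbb K)$ for an arbitrary field $\mathbb K$, regarded as a discrete group, or*
2. *a group acting with finite vertex stabilizers on a thick locally finite building of type $\widetilde A_2$.*

*Then there is a net of finitely supported functions on $\Gamma$, converging pointwise to $1$, whose Fourier multipliers are completely contractive on $L_p(\mathcal L\Gamma)$ for all $4/3\le p\le4$. In particular, these spaces have the CCAP.*

The approximations come from explicit semigroups.

**Theorem B.** *Let $4/3\le p\le 4$ and $|\arg z|\le\pi/3$. The following functions are completely contractive Fourier multipliers on $L_p(\mathcal L\Gamma)$:*

1. *$g\mapsto\big(\tfrac13\|g\|_{\rm HS}\|g^{-1}\|_{\rm HS}\big)^{-z}$, for any subgroup $\Gamma\le\mathrm{GL}_3(\mathbb C)$;*
2. *$g\mapsto e^{-z\,d(o,go)}$, for any group $\Gamma$ acting on an $\widetilde A_2$-building with graph distance $d$ and base vertex $o$.*

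In higher rank we strengthen the negative results.

**Theorem C.** *Let $F$ be a local field, let $n\ge3$, and suppose*
$$\Big|\frac1p-\frac12\Big|>\frac1{2(n-1)}.$$
*Then $\mathrm{SL}_n(F)$ fails $\mathrm{AP}^{\rm Schur}_{p,\rm cb}$, and $L_p(\mathcal L\Delta)$ fails the OAP for every lattice $\Delta<\mathrm{SL}_n(F)$.*

Theorem C is new for every $n\ge4$. For $\mathrm{SL}_4$ it replaces $p>4$ by $p>3$, and for $\mathrm{SL}_5$ it replaces $p>3$ by $p>8/3$.

Thus both parts of de la Salle's question have a positive answer for $d=2$, and the second part has a negative answer for every $d\ge3$. We do not settle the first part for $d\ge3$. A positive answer there would imply a form of the Kakeya conjecture in $\mathbb R^d$ [S2].

**Corollary D.**

1. *Let $\Gamma$ be a lattice in $\mathrm{SL}_3(F)$, or a group acting properly and cocompactly on a thick locally finite $\widetilde A_2$-building. Then each of the OAP, CBAP and CCAP holds for $L_p(\mathcal L\Gamma)$ if and only if $4/3\le p\le4$.*
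2. *Let $\Gamma$ be as in Theorem A, and let $\Delta$ be a lattice in $\mathrm{SL}_n(F)$ with $n\ge4$. Then $\mathcal L\Delta$ is not isomorphic to a von Neumann subalgebra of $M_N(\mathcal L\Gamma)$ for any $N$. In particular, $\mathcal L\,\mathrm{PSL}_n(\mathbb Z)$ does not embed into $\mathcal L\,\mathrm{SL}_3(\mathbb Z)$.*

A classification of finite index bimodules for property (T) lattices in characteristic zero has been announced in [O]. Part 2 has no restriction on the index or the characteristic.

### Method

Our method involves prefix filtrations, as does the work of González-Pérez, Lyu, Parcet, Pérez-García, Wang and Zhao [GLPPWZ]. They analyse radial multipliers on free groups through the filtration given by the relations "two words have the same first $m$ letters". The same filtration is applied to Schur multipliers on trees in [GPPW]. Summing these relations over $m$ gives a positive semidefinite kernel, the length of the common prefix.

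In an $\widetilde A_2$-building there are two prefix filtrations at each vertex $x$. Let $J_x(y,z)$ be the sum of the two common prefix lengths. We show that $J_x(y,z)+d(y,z)$ is symmetric in $x,y,z$, exactly as in a tree. This symmetry alone makes $e^{-td}$ completely contractive on $L_4$. The proof uses the filtrations at all base points at once. It is therefore $\Gamma$-invariant and applies to Fourier multipliers. Over $\mathbb R$ and $\mathbb C$, mixed discriminants supply an exact analogue of $J$.

The use of an algebraic identity to obtain an $L_4$ bound is in the tradition of Cotlar's identity and its free version by Mei and Ricard [MR].

Sections 2–4 contain the whole proof for $\mathrm{SL}_3(\mathbb Z)$. Sections 5 and 6 complete Theorems A and B. Section 7 proves Theorem C, and Section 8 proves Corollary D.

### Notation

A *Fourier polynomial* is a finite sum $f=\sum_g f_g\otimes\lambda_g$ with $f_g\in M_N(\mathbb C)$. Put $\tau(f)=\operatorname{Tr}f_e$ and $\|f\|_p=\tau(|f|^p)^{1/p}$. For $\varphi:\Gamma\to\mathbb C$, let $T_\varphi f=\sum_g\varphi(g)f_g\otimes\lambda_g$. The completely bounded norm of $T_\varphi$ on $L_p(\mathcal L\Gamma)$ is
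$$\|\varphi\|_{\mathcal M_p}=\sup\{\|T_\varphi f\|_p:\ N\ge1,\ \|f\|_p\le1\};$$
see [LS, §1.1].

The functions of finite norm form a Banach algebra $\mathcal M_p$ under pointwise multiplication, and $\|\varphi\|_\infty\le\|\varphi\|_{\mathcal M_p}\le\|\varphi\|_{\ell_1}$. Entrywise conjugation of the coefficients $f_g$ shows that $\varphi$ and $\bar\varphi$ have the same norm. Duality and interpolation then give
$$\|\varphi\|_{\mathcal M_p}\le\|\varphi\|_{\mathcal M_4}\qquad(4/3\le p\le4).$$
So it suffices to prove Theorems A and B for $p=4$.

## 2. A criterion for complete contractivity on $L_4$

**Definition 2.1.** A *tripod structure* on a set $X$ consists of a symmetric function $d:X^2\to[0,\infty)$ vanishing on the diagonal, together with real symmetric kernels $J_x:X^2\to\mathbb R$ for $x\in X$, such that:

* **(T1)** each $J_x$ is positive semidefinite, and $J_x(y,y)=d(x,y)$;
* **(T2)** $J_x(y,z)+d(y,z)$ is invariant under all permutations of $x,y,z$.

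A *tripod function* on $\Gamma$ is a function $\psi(g)=d(o,go)$, where $o\in X$ and $\Gamma$ acts on $X$ preserving a tripod structure.

For example, on $\mathbb R$ take the usual distance and let $J_x(y,z)$ be the length of $[x,y]\cap[x,z]$. The quantity in (T2) is then the diameter of $\{x,y,z\}$. Hence the absolute value of any homomorphism $\Gamma\to\mathbb R$ is a tripod function.

Pulling back along the orbit map, we may always take $X=\Gamma$ with the left translation action, so that $d(x,y)=\psi(x^{-1}y)$. In particular, finite sums of tripod functions are tripod functions.

**Theorem 2.2.** *If $\psi$ is a tripod function and $|\arg z|\le\pi/3$, then $\|e^{-z\psi}\|_{\mathcal M_4}\le1$.*

*Proof.* For a Fourier polynomial $f$, put $E(f)=\tau\big((T_\psi f)f^*ff^*\big)$. If $f_t=T_{e^{-tz\psi}}f$, then
$$\frac{d}{dt}\|f_t\|_4^4=-4\operatorname{Re}\big(zE(f_t)\big).$$
It therefore suffices to prove that $\operatorname{Re}(zE(f))\ge0$ for every $f$.

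*Step 1: sums over quadrilaterals.* Take $X=\Gamma$. Write $f(x,y)=f_{x^{-1}y}$ and
$$Q(x,y,x',y')=\operatorname{Tr}\big[f(x,y)\,f(x',y)^*\,f(x',y')\,f(x,y')^*\big].$$
For a function $w$ on $\Gamma^4$ that is invariant under simultaneous left translation, set
$$\Lambda(w)=\sum_{(x,y,x',y')\in\Gamma\backslash\Gamma^4}w(x,y,x',y')\,Q(x,y,x',y').$$
This is a finite sum. It can be computed by fixing any one of the four variables to be $e$. Expanding the trace gives $E(f)=\Lambda(d(x,y))$.

By cyclicity of the trace, $Q$ is invariant under $(x,y,x',y')\mapsto(x',y',x,y)$. We may therefore define
$$\begin{aligned}
a&=\Lambda(J_x(y,y'))=\Lambda(J_{x'}(y,y')), &\quad \alpha&=\Lambda(d(x,x')), &\quad u&=\Lambda(J_{x'}(x,y)),\\
b&=\Lambda(J_y(x,x'))=\Lambda(J_{y'}(x,x')), & \beta&=\Lambda(d(y,y')), & v&=\Lambda(J_{y'}(x,y)).
\end{aligned}$$

*Step 2: two Cauchy–Schwarz inequalities.* By (T1) there are Hilbert space vectors $\xi(g)$ with $J_e(g,h)=\langle\xi(g),\xi(h)\rangle$ and $\|\xi(g)\|^2=d(e,g)$. Give $M_N(\mathbb C)$ the inner product $\operatorname{Tr}(AB^*)$.

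First fix $x'=e$, and put $B_{x,y}=f(x,y)f(e,y)^*$. Then $Q=\langle B_{x,y},B_{x,y'}\rangle$. The vectors
$$U_x=\sum_y\xi(y)\otimes B_{x,y},\qquad V_x=\xi(x)\otimes\sum_yB_{x,y}$$
satisfy
$$\sum_x\|U_x\|^2=a,\qquad\sum_x\|V_x\|^2=\alpha,\qquad\sum_x\langle U_x,V_x\rangle=u.$$
Hence $a,\alpha\ge0$ and $|u|\le(a+\alpha)/2$.

Next fix $y'=e$, and put $C_{x,y}=f(x,e)^*f(x,y)$. Then $Q=\langle C_{x,y},C_{x',y}\rangle$. The vectors
$$U'_y=\sum_x\xi(x)\otimes C_{x,y},\qquad V'_y=\xi(y)\otimes\sum_xC_{x,y}$$
satisfy
$$\sum_y\|U'_y\|^2=b,\qquad\sum_y\|V'_y\|^2=\beta,\qquad\sum_y\langle U'_y,V'_y\rangle=v.$$
Hence $b,\beta\ge0$ and $|v|\le(b+\beta)/2$.

*Step 3: the symmetry.* Apply (T2) to the triples $(x,y,x')$ and $(x,y,y')$:
$$\begin{aligned}
d(x,y)&=J_y(x,x')+d(x,x')-J_{x'}(x,y),\\
d(x,y)&=J_x(y,y')+d(y,y')-J_{y'}(x,y).
\end{aligned}$$
Applying $\Lambda$ gives $E(f)=b+\alpha-u$ and $E(f)=a+\beta-v$. Put $S=a+b+\alpha+\beta\ge0$. Then
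$$|2E(f)-S|=|u+v|\le S/2.$$
Since $\operatorname{Re}z\ge|z|/2$, we conclude that
$$2\operatorname{Re}(zE(f))\ge S\operatorname{Re}z-\tfrac12S|z|\ge0.\qquad\square$$

## 3. A tripod function on $\mathrm{GL}_3(\mathbb C)$

**Proposition 3.1.** *The function*
$$\psi(g)=2\log\big(\tfrac13\|g\|_{\rm HS}\|g^{-1}\|_{\rm HS}\big)$$
*is a tripod function on $\mathrm{GL}_3(\mathbb C)$.*

*Proof.* Let $X$ be the set of positive definite Hermitian $3\times3$ matrices of determinant $1$. The group acts transitively on $X$ by $g\cdot x=|\det g|^{-2/3}gxg^*$.

Let $D$ be the mixed discriminant, that is, the symmetric real trilinear form on Hermitian matrices with $D(x,x,x)=\det x$. The action is linear and preserves $\det$, so it preserves $D$. The coefficient of $st$ in $\det(I+sy+tz)$ gives
$$D(I,y,z)=\tfrac16\big(\operatorname{tr}y\operatorname{tr}z-\operatorname{tr}(yz)\big).$$
In particular, for $y\in X$,
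$$D(I,I,y)=\tfrac13\operatorname{tr}y,\qquad D(I,y,y)=\tfrac13\operatorname{tr}(y^{-1}).\tag{3.1}$$

For $y\in X$, put
$$w(y)=\sqrt{\tfrac32}\,\Big(\frac{y}{\operatorname{tr}y}-\frac I3\Big).$$
Since $\operatorname{tr}(y^2)<(\operatorname{tr}y)^2$, we have $\|w(y)\|_{\rm HS}<1$. Moreover,
$$\frac{D(I,y,z)}{D(I,I,y)\,D(I,I,z)}=\frac32\Big(1-\frac{\operatorname{tr}(yz)}{\operatorname{tr}y\operatorname{tr}z}\Big)=1-\langle w(y),w(z)\rangle.\tag{3.2}$$
This is the Lorentzian signature behind Alexandrov's inequality for mixed discriminants.

By (3.2) and transitivity, $D>0$ on $X^3$. Define $h=\log D$ and
$$j_x(y,z)=h(x,x,y)+h(x,x,z)-h(x,y,z).$$
By (3.2),
$$j_I(y,z)=\sum_{k\ge1}\frac1k\langle w(y),w(z)\rangle^k.$$
This kernel is positive semidefinite by the Schur product theorem. By invariance, so is every $j_x$.

Now put $h^*(x,y,z)=h(x^{-1},y^{-1},z^{-1})$ and $j^*_x(y,z)=j_{x^{-1}}(y^{-1},z^{-1})$. These functions are also invariant, because $(g\cdot x)^{-1}=(g^*)^{-1}\cdot x^{-1}$. By (3.1) and invariance, $h^*(x,x,y)=h(x,y,y)$. So the symmetric function $H=h+h^*$ satisfies
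$$H(x,x,y)=H(x,y,y)=h(x,x,y)+h(x,y,y)=:d(x,y).$$

The kernel
$$J_x(y,z):=j_x(y,z)+j_x^*(y,z)=d(x,y)+d(x,z)-H(x,y,z)$$
is positive semidefinite, and $J_x(y,y)=d(x,y)$. In particular $d\ge0$, and clearly $d(x,x)=0$. Also
$$J_x(y,z)+d(y,z)=d(x,y)+d(x,z)+d(y,z)-H(x,y,z)$$
is symmetric. Thus $(d,J)$ is an invariant tripod structure. Finally, (3.1) gives $d(I,g\cdot I)=\psi(g)$. $\square$

Theorem B(1) follows from Theorem 2.2.

## 4. Finitely supported multipliers

Let $\mathcal M_4^0$ be the norm closure in $\mathcal M_4$ of the finitely supported functions. It contains $\ell_1(\Gamma)$.

Let $\mathcal U$ be the closure, for pointwise convergence, of the set of finitely supported $\varphi$ with $\|\varphi\|_{\mathcal M_4}\le1$. It contains the unit ball of $\mathcal M_4^0$. Theorem A asserts that $1\in\mathcal U$. The CCAP then follows because Fourier polynomials are dense in $L_p$.

We use analytic continuation, in the manner of De Cannière and Haagerup [DH].

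**Lemma 4.1.** *Let $\psi$ be a tripod function, let $\theta\in\mathcal M_4$, and let $\mathcal E\subset\mathcal M_4$ be a closed subspace. If $\theta e^{-t\psi}\in\mathcal E$ for all large $t$, then $\theta e^{-t\psi}\in\mathcal E$ for all $t>0$.*

*Proof.* Suppose the disc $|z-z_0|\le r$ lies in the open sector $|\arg z|<\pi/3$. For each Fourier polynomial $f$, the function $z\mapsto T_{\theta e^{-z\psi}}f$ is entire. By Theorem 2.2 its $L_4$ norm on the disc is at most $\|\theta\|_{\mathcal M_4}\|f\|_4$. Cauchy's estimates give
$$\|\theta\psi^ke^{-z_0\psi}\|_{\mathcal M_4}\le k!\,r^{-k}\|\theta\|_{\mathcal M_4}.$$
So the Taylor series of $z\mapsto\theta e^{-z\psi}$ at $z_0$ converges in $\mathcal M_4$ for $|z-z_0|<r$. This map is therefore holomorphic on the sector. Its image in $\mathcal M_4/\mathcal E$ vanishes on a half-line, hence everywhere. $\square$

**Corollary 4.2.** *If $\Gamma$ has a tripod function $\psi$ with $e^{-t\psi}\in\ell_1(\Gamma)$ for some $t>0$, then $1\in\mathcal U$.*

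*Proof.* By Lemma 4.1 and Theorem 2.2, $e^{-t\psi}$ lies in the unit ball of $\mathcal M_4^0$ for every $t>0$. Let $t\to0$. $\square$

On $\mathrm{SL}_3(\mathbb Z)$, the function of Proposition 3.1 satisfies $e^{-t\psi(g)}\le(3/\|g\|_{\rm HS})^{2t}$. This is summable for $2t>9$. **This proves Theorem A for $\mathrm{SL}_3(\mathbb Z)$.**

## 5. The two prefix filtrations of an $\widetilde A_2$-building

Let $X$ be the vertex set of a building of type $\widetilde A_2$, not necessarily locally finite. Vertices have types in $\mathbb Z/3$. Orient each edge in the direction in which the type increases by $1$. We use the following standard facts [AB, Chapters 4 and 11].

* Each apartment is a triangulated plane with vertex set $\mathbb Z^3/\mathbb Z(1,1,1)$ and oriented edges $a\to a+e_i$. These coordinates are unique up to translations and permutations.
* Any two simplices lie in a common apartment.
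* If two apartments meet, their intersection is an intersection of half-apartments. It is fixed pointwise by a type-preserving isomorphism between the two apartments.
* For a chamber $C$ in an apartment $A$, there is a type-preserving simplicial retraction $\rho_{A,C}$ onto $A$. It maps every apartment containing $C$ isomorphically onto $A$.

Let $\delta(w,u)$ be the least length of an oriented path from $w$ to $u$. Retractions do not increase $\delta$, so $\delta$ can be computed in any apartment containing both vertices:
$$\delta(w,u)=3\max_i(w_i-u_i)-\sum_i(w_i-u_i).\tag{5.1}$$
Similarly, the graph distance is
$$d(w,u)=\max_i(w_i-u_i)-\min_i(w_i-u_i)=\tfrac13\big(\delta(w,u)+\delta(u,w)\big).$$

Let $M$ be the set of indices at which $w-u$ attains its maximum. Then (5.1) gives
$$\delta(w,u+e_i)-\delta(w,u)=\begin{cases}-2&\text{if }M=\{i\},\\ \ \ 1&\text{otherwise,}\end{cases}\tag{5.2}$$
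$$\delta(w,u-e_i)-\delta(w,u)=\begin{cases}\ \ 2&\text{if }i\in M,\\-1&\text{otherwise.}\end{cases}\tag{5.3}$$

Given $x,y\in X$, choose an apartment and coordinates in which $y=x+me_1-ne_3$ with $m,n\ge0$. Define
$$W_x(y)=\{x+ke_1:1\le k\le m\},\qquad W^*_x(y)=\{x-ke_3:1\le k\le n\}.$$
These are the two sides issuing from $x$ of the parallelogram spanned by $x$ and $y$. That parallelogram is the intersection of all half-apartments of the chosen apartment that contain $x$ and $y$. It therefore lies in every apartment containing $x$ and $y$, and the two sets do not depend on the choices made. Reversing the orientation of all edges exchanges $W$ and $W^*$.

The two common prefix lengths are
$$j_x(y,z)=|W_x(y)\cap W_x(z)|,\qquad j_x^*(y,z)=|W^*_x(y)\cap W^*_x(z)|.$$

**Lemma 5.1.** *For all $x,y,z\in X$,*
$$\delta(y,x)+\delta(z,x)-3j_x(y,z)=\min_{u\in X}\big(\delta(x,u)+\delta(y,u)+\delta(z,u)\big).$$

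For Bruhat–Tits buildings, minima of this kind were studied by Le and O'Dorney [LO]. The proof below works in every $\widetilde A_2$-building.

*Proof.* Let $\Phi(u)$ be the sum on the right, and put $k=j_x(y,z)$. List $W_x(y)$ in order as $u_1,\dots,u_m$, and put $u_0=x$. In coordinates one sees that
$$W_x(u_l)=\{u_1,\dots,u_l\},\qquad W_{u_l}(y)=\{u_{l+1},\dots,u_m\},$$
$$\delta(x,u_l)=l,\qquad\delta(y,u_l)=\delta(y,x)-2l.$$
The same statements hold for $W_x(z)$. So $W_x(y)\cap W_x(z)=\{u_1,\dots,u_k\}$, and this is an initial segment of both sets.

Put $c=u_k$. Then
$$\Phi(c)=\delta(y,x)+\delta(z,x)-3k,\qquad W_c(x)=\emptyset,\qquad W_c(y)\cap W_c(z)=\emptyset.$$
We must show that $c$ minimizes $\Phi$.

*Neighbours of $c$.* Let $u$ be adjacent to $c$. For each $w\in\{x,y,z\}$, compute the increment $\delta(w,u)-\delta(w,c)$ in an apartment containing $w$ and the edge $\{c,u\}$.

Suppose $c\to u$. By (5.2), the increment is $-2$ if $u\in W_c(w)$ and $1$ otherwise. The first case occurs for at most one of the three terms. Hence $\Phi(u)\ge\Phi(c)$.

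Suppose $u\to c$. By (5.3), each increment is $2$ or $-1$, so it suffices to find one that equals $2$. In an apartment containing $x,c,u$ we have $c=x+ke_l$ and $u=c-e_i$ for some $l,i$. If the increment for $x$ is $-1$, then (5.3) forces $k\ge1$ and $i=l$. In that case $u=u_{k-1}$, and the increment for $y$ is $2$. Again $\Phi(u)\ge\Phi(c)$.

*Arbitrary vertices.* Let $u\neq c$. Choose an apartment $A$ containing $c$ and $u$. Choose a chamber $C\subset A$ with vertex $c$ that contains an initial piece of the Euclidean segment $[c,u]$. With $\rho=\rho_{A,C}$, define
$$\widetilde\Phi(a)=\delta(\rho x,a)+\delta(\rho y,a)+\delta(\rho z,a)$$
for all points $a$ of the plane $A$, using formula (5.1).

This function is convex, and it is affine on each chamber. On the vertices of $A$ we have $\widetilde\Phi\le\Phi$. Equality holds on the vertices of $C$, because each of $x,y,z$ lies in an apartment containing $C$.

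By the result for neighbours, $\widetilde\Phi\ge\widetilde\Phi(c)$ on $C$. Convexity along $[c,u]$ now gives
$$\Phi(u)\ge\widetilde\Phi(u)\ge\widetilde\Phi(c)=\Phi(c).\qquad\square$$

**Proposition 5.2.** *The graph distance $d$ and the kernels $J_x=j_x+j_x^*$ form a tripod structure on $X$. It is invariant under every automorphism of the building.*

*Proof.* The kernels $j_x$ and $j_x^*$ are Gram kernels of indicator functions in $\ell_2(X)$, and $J_x(y,y)=m+n=d(x,y)$. This is (T1).

Add the identity of Lemma 5.1 to the same identity for the reversed orientation. The sum of the left sides is
$$3\big(d(x,y)+d(x,z)-J_x(y,z)\big),$$
and the sum of the right sides is symmetric in $x,y,z$. Dividing by $3$ and subtracting from $d(x,y)+d(x,z)+d(y,z)$ gives (T2).

An automorphism permutes the three types, so it preserves or reverses the orientation. In either case it preserves $d$ and $J$. $\square$

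Theorem B(2) follows from Theorem 2.2.

A thick locally finite $\widetilde A_2$-building has constant vertex degree. If $\Gamma$ acts on it with finite vertex stabilizers, then $\sum_ge^{-t\,d(o,go)}<\infty$ for large $t$. So Theorem A(2) follows from Corollary 4.2.

## 6. Arbitrary subgroups of $\mathrm{GL}_3(\mathbb K)$

We combine Sections 3 and 5 by the valuation method of Guentner, Higson and Weinberger [GHW], in the two-step form used in [GTY].

Extending a multiplier by zero from a subgroup does not increase its norm, since this amounts to composing with a conditional expectation. We may therefore assume that $\Gamma$ is finitely generated. Then $\Gamma\subset\mathrm{GL}_3(A)$ for a finitely generated domain $A$.

By Noether normalization, after inverting an integer $M\ge1$ in characteristic zero, $A$ is integral over a polynomial ring
$$R=\mathbb F_\ell[t_1,\dots,t_k]\qquad\text{or}\qquad R=\mathbb Z[1/M][t_1,\dots,t_k].$$
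Let $\mathbb K_0$ be the fraction field of $R$. Replace $\mathbb K$ by a finite normal extension of $\mathbb K_0$ containing $A$, and let $r$ be its degree.

Let $V_0$ consist of the following valuations of $\mathbb K_0$: the valuation $-\deg$ if $k\ge1$, and, in characteristic zero, the Gauss valuations at the primes dividing $M$. Let $V$ be the set of all their extensions to $\mathbb K$. It is a finite set of discrete valuations, stable under $\operatorname{Aut}(\mathbb K/\mathbb K_0)$. For an integer $N\ge0$, put
$$A_N=\{a\in A:\ v(a)\ge-N\text{ for all }v\in V\}.$$

**Lemma 6.1.** *For each $N$ there are a constant $C$ and a finite, possibly empty, set $\Sigma$ of embeddings $\mathbb K\to\mathbb C$ such that*
$$\#\{a\in A_N:\ |\sigma(a)|\le T\text{ for all }\sigma\in\Sigma\}\le CT^C\qquad(T\ge1).$$

*Proof.* Let $a\in A_N$. Its minimal polynomial over $\mathbb K_0$ has degree at most $r$. The coefficients lie in $R$, since $R$ is integrally closed. The roots are conjugates of $a$, so they have valuation at least $-N$ at every $v\in V$. Each coefficient $P$ therefore satisfies $v(P)\ge-rN$ for all $v\in V_0$. Thus $P$ is a polynomial of degree at most $rN$ with coefficients in $\mathbb F_\ell$, respectively in $M^{-rN}\mathbb Z$.

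In positive characteristic this shows that $A_N$ is finite, and we take $\Sigma=\emptyset$.

In characteristic zero, the points of $\mathbb C^k$ with algebraically independent coordinates are dense. Choose finitely many such points $\zeta$ so that evaluation at them is injective on complex polynomials of degree at most $rN$. Each $\zeta$ defines an embedding $\mathbb K_0\to\mathbb C$. Let $\Sigma$ consist of all extensions of these embeddings to $\mathbb K$.

If $|\sigma(a)|\le T$ for all $\sigma\in\Sigma$, then $|P(\zeta)|\le(2T)^r$ for each $P$ and $\zeta$ as above. So the coefficients of $P$ are $O(T^r)$. This leaves polynomially many choices for the minimal polynomial, and hence for $a$. $\square$

*Proof of Theorem A(1).*

*Step 1: the discrete valuations.* For $v\in V$, let $\bar v$ be the multiple of $v$ with value group $\mathbb Z$. The group $\mathrm{GL}_3(\mathbb K)$ acts on the $\widetilde A_2$-building of homothety classes of lattices for $v$ [AB, §6.9]. Let $o$ be the class of the standard lattice. If the elementary divisors of $g$ have exponents $a_1\ge a_2\ge a_3$, then
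$$\psi_v(g):=d(o,go)+|\bar v(\det g)|=(a_1-a_3)+|a_1+a_2+a_3|.$$
By Proposition 5.2, $\psi_v$ is a tripod function. Every entry of $g$ satisfies $\bar v(g_{ij})\ge a_3\ge-\psi_v(g)$.

So $\psi_0=\sum_{v\in V}\psi_v$ is an integer-valued tripod function on $\Gamma$, and $\psi_0(g)\le N$ implies that all entries of $g$ lie in $A_N$.

Since $|\arg(2+is)|\le\pi/3$ for $|s|\le\pi$, Theorem 2.2 and the formula
$$1_{\{\psi_0=N\}}=\frac{e^{2N}}{2\pi}\int_{-\pi}^{\pi}e^{-(2+is)\psi_0}e^{iNs}\,ds$$
give $\|1_{\{\psi_0=N\}}\|_{\mathcal M_4}\le e^{2N}$.

Let $\mathcal E_0$ be the space of those $\theta\in\mathcal M_4$ on whose support $\psi_0$ is bounded, and let $\mathcal E$ be its norm closure. The last estimate shows that $e^{-t\psi_0}\in\mathcal E$ for $t>2$. By Lemma 4.1, $e^{-t\psi_0}$ lies in the unit ball of $\mathcal E$ for all $t>0$. These functions tend to $1$ pointwise as $t\to0$. It therefore suffices to show that the unit ball of $\mathcal E_0$ is contained in $\mathcal U$.

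*Step 2: the complex embeddings.* Let $\|\theta\|_{\mathcal M_4}\le1$, and suppose $\psi_0\le N$ on the support of $\theta$. With $\psi$ as in Proposition 3.1, the function
$$\Psi(g)=\psi(g)+\big|\log|\det g|\big|$$
is a tripod function on $\mathrm{GL}_3(\mathbb C)$. Since $\|g^{-1}\|_{\rm HS}\ge|\det g|^{-1/3}$, we have $\|g\|_{\rm HS}\le3e^{\Psi(g)}$.

Take $\Sigma$ from Lemma 6.1 and put $\psi_\infty(g)=\sum_{\sigma\in\Sigma}\Psi(\sigma(g))$. By that lemma, the number of $g$ in the support of $\theta$ with $\psi_\infty(g)\le s$ grows at most exponentially in $s$. Hence $\theta e^{-t\psi_\infty}\in\ell_1(\Gamma)$ for large $t$.

By Lemma 4.1, $\theta e^{-t\psi_\infty}$ lies in the unit ball of $\mathcal M_4^0$ for all $t>0$. Letting $t\to0$ gives $\theta\in\mathcal U$. $\square$

## 7. The obstruction for $\mathrm{SL}_n$

We follow the strategy of Lafforgue [L] and Lafforgue–de la Salle [LS]: a local Hölder estimate is propagated through the Weyl chamber. The gain comes from using a Heisenberg subgroup of the full dimension $2(n-2)+1$ for *every* simple root.

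### 7.1. Facts from [LS]

Let $G=\mathrm{SL}_n(F)$, and let $S_p$ denote the Schatten class. For a bounded continuous $\varphi:G\to\mathbb C$, let $\|\varphi\|_{\mathcal S_p}$ be the supremum of the norms on $S_p$ of the finite Schur multipliers $[\varphi(g_ih_j)]_{i,j}$. Repetitions among the $g_i$ and $h_j$ are allowed. This norm is invariant under left and right translations and dominates $\|\varphi\|_\infty$.

By [LS, Theorem 1.19], it equals the completely bounded norm of the Schur multiplier $\varphi(g^{-1}h)$ on $S_p(L_2G)$. By the same theorem, it bounds the norm of the Schur multiplier $\varphi(g(\omega)h(\omega'))$ on $S_p(L_2\Omega)$, for every compact space $\Omega$ with a Radon measure and all continuous maps $g,h:\Omega\to G$.

The group $G$ has $\mathrm{AP}^{\rm Schur}_{p,\rm cb}$ if some net in the Fourier algebra $A(G)\subset C_0(G)$ is bounded in this norm and converges to $1$ uniformly on compact sets. We use two further facts.

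* The property is the same for $p$ and its conjugate exponent, and it passes to closed subgroups [LS, Proposition 2.3].
* If $\Delta<G$ is a lattice and $L_p(\mathcal L\Delta)$ has the OAP, then $G$ has $\mathrm{AP}^{\rm Schur}_{p,\rm cb}$ [LS, Corollary 3.13 and Theorem 2.5].

So it suffices to disprove $\mathrm{AP}^{\rm Schur}_{p,\rm cb}$ when $F$ is $\mathbb R$ or non-archimedean, and
$$p>2+\frac2m,\qquad m=n-2.$$
We use the following notation. In the non-archimedean case, $\mathcal O$ is the ring of integers and $|\cdot|$ is the normalized absolute value.

| | $F=\mathbb R$ | $F$ non-archimedean |
|---|---|---|
| $B$ | $[0,1]$ | $\mathcal O$ |
| $I$ | $[-m-3,m+3]$ | $\mathcal O$ |
| $\varpi$ | $2$ | the inverse of a uniformizer |
| $K$ | $\mathrm{SO}(n)$ | $\mathrm{SL}_n(\mathcal O)$ |
| $\chi$ | $s\mapsto e^{2\pi is}$ | an additive character of conductor $\mathcal O$ |

Normalize Haar measure so that $B$ has measure $1$. Let $L$ be the measure of $I$, let $q=|\varpi|>1$, and put $\Omega=B^m\times I$. Constants $C,c>0$ depend only on $F,n,p$.

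### 7.2. A Hölder estimate

The next lemma is a variant of the estimates in [LS].

**Lemma 7.1.** *Let $b$ be a continuous function on $\Omega^2$ whose Schur multiplier has norm at most $1$ on $S_p(L_2\Omega)$. Let $\Phi:F\to\mathbb C$ be continuous, and suppose that*
$$\big|b((x,s),(y,t))-\Phi(s+t+x\cdot y)\big|\le\varepsilon\quad\text{on }\Omega^2.$$
*Then $|\Phi(h)-\Phi(0)|\le2\varepsilon+C|h|^c$ for all $h\in B$.*

*Proof.* Let $\eta$ be the $L_1$-normalized indicator of a ball about $0$ of radius at most $1$. Put $\kappa=\eta(\cdot-h)-\eta$.

Regard $I$ as the compact group $\mathbb R/L\mathbb Z$, respectively $\mathcal O$. Let $\tilde\kappa$ be the $L$-periodization of $\kappa$, respectively $\kappa$ itself. Let $A$ be the operator on $L_2\Omega$ with kernel $\tilde\kappa(s+t+x\cdot y)$.

For $s\in B$ and $x,y\in B^m$, the set $s+x\cdot y+I$ contains the support of $\kappa$, and $\tilde\kappa=\kappa$ almost everywhere on it. Write $b\circ A$ for the Schur product. Then $\langle(b\circ A)1_\Omega,1_{B^{m+1}}\rangle$ differs from $\int_F\Phi\kappa$ by at most $2\varepsilon$. Hence
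$$\Big|\int_F\Phi\kappa\Big|\le2\varepsilon+\sqrt L\,\|A\|_p.\tag{7.1}$$

The characters of $I$ are $t\mapsto\chi(\xi t)$. Here $\xi$ runs over $\Xi=L^{-1}\mathbb Z$, respectively over a set $\Xi\ni0$ of representatives of $F/\mathcal O$. Fourier expansion in $s$ and $t$ shows that $A$ has the same singular values as
$$\bigoplus_{\xi\in\Xi}\hat\kappa(\xi)\,\mathcal F_\xi .$$
Here $\hat\kappa(\xi)=\int_F\kappa(s)\chi(-\xi s)\,ds$, and $\mathcal F_\xi$ is the operator on $L_2(B^m)$ with kernel $\chi(\xi\,x\cdot y)$.

We have $\|\mathcal F_\xi\|_2=1$. For $\xi\neq0$, Plancherel's theorem gives $\|\mathcal F_\xi\|_\infty\le|\xi|^{-m/2}$. Therefore
$$\|\mathcal F_\xi\|_p^p\le|\xi|^{-m(p-2)/2}.$$

Since $m(p-2)/2>1$, we can choose $0<c\le1$ with $m(p-2)/2-cp>1$. We have $|\hat\kappa(\xi)|\le|\chi(\xi h)-1|\le C|\xi h|^c$. Thus
$$\|A\|_p^p\le C|h|^{cp}\sum_{\xi\in\Xi\setminus\{0\}}|\xi|^{cp-m(p-2)/2}\le C|h|^{cp}.$$
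The sum converges because $\Xi$ has $O(T)$ nonzero elements of absolute value at most $T$.

This bound does not depend on $\eta$. Insert it in (7.1) and shrink the ball to $0$. $\square$

### 7.3. One step along a simple root

Fix a compactly supported $K$-biinvariant probability density $\nu$ on $G$. Take it smooth if $F=\mathbb R$, and constant on $K$ with support $K$ otherwise. Given $\varphi_0\in C_0(G)$ with $\|\varphi_0\|_{\mathcal S_p}\le1$, put
$$\varphi(g)=\iint\varphi_0(g_1gg_2)\,\nu(g_1)\nu(g_2)\,dg_1\,dg_2.$$
Then $\varphi\in C_0(G)$ is $K$-biinvariant, and $\|\varphi\|_{\mathcal S_p}\le1$. Moving translations onto $\nu$ gives
$$|\varphi(lgr)-\varphi(g)|\le C\big(\|l-1\|+\|r-1\|\big)\qquad(l,g,r\in G),\tag{7.2}$$
where $\|\cdot\|$ is the largest absolute value of a matrix entry.

For $\mu\in\mathbb Z^n$ with coordinate sum zero, write $a_\mu=\operatorname{diag}(\varpi^{\mu_1},\dots,\varpi^{\mu_n})$.

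**Lemma 7.2.** *Let $k\ge1$ be an integer, and suppose $\mu_j-\mu_{j+1}\ge3k$ for all $j$. Then, for each $1\le i<n$,*
$$|\varphi(a_{\mu+e_i-e_{i+1}})-\varphi(a_\mu)|\le Cq^{-ck}.$$

*Proof.* Index the coordinates of $F^m$ by $j\in\{1,\dots,n\}\setminus\{i,i+1\}$. Define $u(s)=1+sE_{i,i+1}$ and
$$r(x)=1+\sum_{j<i}x_jE_{j,i+1}+\sum_{j>i+1}x_jE_{i,j},$$
$$l(y)=1-\sum_{j<i}y_jE_{i,j}+\sum_{j>i+1}y_jE_{j,i+1}.$$
The products of $E_{i,i+1}$ with $r(x)-1$ and with $l(y)-1$, in either order, vanish. Also
$$(r(x)-1)(l(y)-1)=\sum_{j>i+1}x_jy_j\,E_{i,i+1},\qquad(l(y)-1)(r(x)-1)=-\sum_{j<i}x_jy_j\,E_{i,i+1}.$$
Consequently
$$r(x)\,u(s+t)\,l(y)=l(y)\,u(s+t+x\cdot y)\,r(x).\tag{7.3}$$

Put $a=a_\mu$ and define, on $\Omega^2$,
$$b((x,s),(y,t))=\varphi\Big(a\,r(\varpi^{-k}x)\,u(\varpi^ks)\cdot u(\varpi^kt)\,l(\varpi^{2k}y)\Big).$$
By §7.1, its Schur multiplier has norm at most $1$. By (7.3), the argument of $\varphi$ equals
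$$\big(a\,l(\varpi^{2k}y)\,a^{-1}\big)\cdot a\,u\big(\varpi^k(s+t+x\cdot y)\big)\cdot r(\varpi^{-k}x).$$

The matrix $l(y)$ is lower triangular. Conjugation by $a$ multiplies each entry below the diagonal by a scalar of absolute value at most $q^{-3k}$. So the first and last factors are both within $q^{-k}$ of the identity.

By (7.2), Lemma 7.1 applies with $\Phi(s)=\varphi(a\,u(\varpi^ks))$ and $\varepsilon=Cq^{-k}$. It gives
$$|\varphi(a\,u(Z))-\varphi(a)|\le Cq^{-ck}\qquad(Z\in\varpi B).\tag{7.4}$$

The matrix $a\,u(Z)$ is diagonal except for the block
$$\begin{pmatrix}\varpi^{\mu_i}&\varpi^{\mu_i}Z\\0&\varpi^{\mu_{i+1}}\end{pmatrix}.$$
Choose $Z\in\varpi B$ so that this block has operator norm $q^{\mu_i+1}$. In the non-archimedean case take $Z=\varpi$. In the real case apply the intermediate value theorem on $[0,2]$.

The determinant of the block does not depend on $Z$. So the Cartan decomposition of the block gives $a\,u(Z)\in K\,a_{\mu+e_i-e_{i+1}}K$. The lemma now follows from (7.4). $\square$

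### 7.4. Proof of Theorem C

The vector $\gamma=(n-1,n-3,\dots,1-n)$ is a sum of a fixed number of simple roots $e_i-e_{i+1}$. Pass from $N\gamma$ to $(N+1)\gamma$ by adding them one at a time. If $N$ is large in terms of $n$, every intermediate vector $\mu$ has all gaps $\mu_j-\mu_{j+1}\ge N$. By Lemma 7.2,
$$|\varphi(a_{(N+1)\gamma})-\varphi(a_{N\gamma})|\le Cq^{-cN/3}.$$

Now sum these inequalities and use $\varphi\in C_0(G)$. After rescaling, we obtain for every $\varphi_0\in C_0(G)$
$$|\varphi(a_{N\gamma})|\le Cq^{-cN/3}\|\varphi_0\|_{\mathcal S_p}.$$

Suppose $\varphi_0$ runs through a bounded net converging to $1$ uniformly on compact sets. Then the left side tends to $1$ for each fixed $N$. For large $N$ this is a contradiction. $\square$

## 8. Proof of Corollary D

(1) For $4/3\le p\le4$, Theorem A gives the CCAP. Outside this range the OAP fails, by Theorem C with $n=3$ for lattices in $\mathrm{SL}_3(F)$, and by [LSW, Theorem 11.1] for lattices of buildings.

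(2) Suppose $\mathcal N\subset M_N(\mathcal L\Gamma)$ is a von Neumann subalgebra with unit $e$, and $\mathcal N\cong\mathcal L\Delta$. By Theorem A, $L_4(M_N(\mathcal L\Gamma))$ has the CCAP.

Compression by $e$, followed by the trace-preserving conditional expectation onto $\mathcal N$, is a completely contractive projection onto $L_4(\mathcal N,\tau)$. So $L_4(\mathcal N,\tau)$ has the CCAP.

The trace $\tau|_{\mathcal N}$ has a central density $h$ of full support with respect to the canonical trace of $\mathcal L\Delta$. The map $x\mapsto h^{1/4}x$ is a complete isometry of $L_4(\mathcal N,\tau)$ onto $L_4(\mathcal L\Delta)$. Thus $L_4(\mathcal L\Delta)$ has the CCAP. This contradicts Theorem C, since $\frac14>\frac1{2(n-1)}$ for $n\ge4$.

Finally, $\mathrm{PSL}_n(\mathbb Z)$ contains a copy of the level $3$ congruence subgroup of $\mathrm{SL}_n(\mathbb Z)$, which is a lattice in $\mathrm{SL}_n(\mathbb R)$. This gives the last assertion. $\square$

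## References

[AB] P. Abramenko, K. S. Brown, *Buildings: Theory and Applications*, Graduate Texts in Mathematics 248, Springer, 2008.

[DH] J. De Cannière, U. Haagerup, *Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups*, Amer. J. Math. 107 (1985).

[dLS] T. de Laat, M. de la Salle, *Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders*, J. Reine Angew. Math. 737 (2018).

[GHW] E. Guentner, N. Higson, S. Weinberger, *The Novikov conjecture for linear groups*, Publ. Math. IHÉS 101 (2005).

[GLPPWZ] A. González-Pérez, B. Lyu, J. Parcet, J. Pérez-García, S. Wang, T. Zhao, *Radial multipliers on mixed-norm spaces over free groups*, arXiv:2611.40307.

[GPPW] A. González-Pérez, J. Parcet, J. Pérez García, S. Wang, *Radial Schur multipliers on trees and the failure of Fourier–Schur transference*, arXiv:2610.15881.

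[GTY] E. Guentner, R. Tessera, G. Yu, *A notion of geometric complexity and its application to topological rigidity*, Invent. Math. 189 (2012).

[JR] M. Junge, Z.-J. Ruan, *Approximation properties for noncommutative $L_p$-spaces associated with discrete groups*, Duke Math. J. 117 (2003).

[L] V. Lafforgue, *Un renforcement de la propriété (T)*, Duke Math. J. 143 (2008).

[LL] X. Lai, S. Liu, *Sharp exponents for completely bounded Schur approximation on $\mathrm{SL}_3$ groups*, arXiv:2612.13184.

[LO] I. Le, E. O'Dorney, *Geometry of positive configurations in affine buildings*, Doc. Math. 22 (2017).

[LS] V. Lafforgue, M. de la Salle, *Noncommutative $L^p$-spaces without the completely bounded approximation property*, Duke Math. J. 160 (2011).

[LSW] J. Lécureux, M. de la Salle, S. Witzel, *Strong property (T), weak amenability and $\ell^p$-cohomology in $\widetilde A_2$-buildings*, arXiv:2010.07043.

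[MR] T. Mei, É. Ricard, *Free Hilbert transforms*, Duke Math. J. 166 (2017).

[O] OpenAI, *Arithmeticity of twisted finite correspondences for lattices over local fields*, preprint, 2026, github.com/openai/math.

[S1] M. de la Salle, *Analysis on simple Lie groups and lattices*, Proceedings of the ICM 2022, EMS Press, 2023.

[S2] M. de la Salle, *Kakeya conjecture and high-rank lattice von Neumann algebras*, arXiv:2602.14623.
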